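\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}

\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\set}[1]{\{\,#1\,\}}

\begin{document}

\title[A Type I Dichotomy]{Nebbia's Conjecture and a Type I Dichotomy
  for Groups Acting on Hyperbolic Spaces}
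\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove Nebbia's conjecture that a closed group of automorphisms of
  a locally finite tree which is transitive on the boundary is CCR.
  The same holds for every Fell line bundle over such a group.  We
  also prove a converse.  Among the totally disconnected groups that
  act non-elementarily on a hyperbolic space with a WPD element, these
  are, modulo compact normal subgroups, the only ones whose von
  Neumann algebra is injective.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theory of induced representations reduces one problem to a smaller
one.  In its modern form it starts with a Fell bundle over a locally
compact groupoid, restricts to an orbit, and then uses the equivalence
theorem of Muhly and Williams \cite[Theorem~6.4]{MW} to replace the
orbit by an isotropy group.  What remains is a locally compact group,
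possibly with a twist.  For example, by results of Clark \cite{Cla}
and van Wyk \cite{vW}, the $C^{*}$-algebra of a groupoid is type~I
exactly when the orbit space is $T_{0}$ and every isotropy group is
type~I.  If an isotropy group has no useful normal subgroups, then the
reduction can go no further, and we must decide by other means whether
the group is type~I.

For discrete groups this was settled by Thoma \cite{Tho}: the type~I
groups are the virtually abelian ones.  No such answer is known for
totally disconnected groups.  Bernstein \cite{Ber} showed that
reductive $p$-adic groups are type~I, and Ol'shanskii \cite{Ols} did
the same for the automorphism group of a regular tree.  In 1999,
Nebbia \cite{Neb} conjectured that every closed group of automorphisms
of a regular tree which is transitive on the boundary is CCR.  This is
also known as the type~I conjecture for groups acting on trees
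\cite{HR}.  Apart from the algebraic groups, it has been verified for
groups with Tits's independence property \cite{Ama,Cio} and for the
groups classified by Radu \cite{Sem}.  These arguments rely on
detailed information about the fixators of finite subtrees.

There has also been progress in the opposite direction.  Houdayer and
Raum \cite{HR} showed that a non-amenable closed group acting
minimally on a locally finite tree must be locally $2$-transitive if
its von Neumann algebra is injective.  Caprace, Kalantar and Monod
\cite{CKM} obtained transitivity on the boundary under the much
stronger hypothesis that the group is type~I.  They also proved that a
type~I hyperbolic locally compact group with a cocompact lattice has a
cocompact amenable subgroup.

Our aim is to settle both directions.  We first show that a totally
disconnected group with a Cartan decomposition of rank one is CCR, as
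is each of its twists (Theorem~\ref{thm-adm}).  This gives Nebbia's
conjecture.  We then consider the groups that act non-elementarily on
a hyperbolic space with a weakly properly discontinuous (WPD) element.
They are the totally disconnected counterparts of the acylindrically
hyperbolic groups, and they include all non-amenable hyperbolic ones.
For such a group, injectivity of the von Neumann algebra already
forces a Cartan decomposition.  No lattice, unimodularity or compact
generation is assumed.  The result is a dichotomy
(Theorem~\ref{thm-main}).  Either the group is, modulo a compact
normal subgroup, a boundary-transitive group of tree automorphisms and
is CCR, or its von Neumann algebra is not injective.

Both halves come from counting double cosets.  Bernstein's argument
uses small compact open subgroups that are normal in a fixed one and
also factor along the Cartan element.  For a general group of tree
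automorphisms there is no evident supply of these.  We use Willis's
tidying procedure \cite{Wil} to obtain the factorization alone.  This
places each Hecke algebra inside a finitely generated subalgebra of a
\emph{larger} Hecke algebra.  That subalgebra has linear growth, and a
theorem of Small, Stafford and Warfield \cite{SSW} supplies a
polynomial identity.  For the converse we adapt Jolissaint's
observation \cite{Jol} that amenability and a Haagerup inequality
\cite{Haa} together imply polynomial growth.  With injectivity in
place of amenability, it is the number of double cosets that grows
polynomially.  On the other hand, an element far from the Cartan
decomposition would produce exponentially many double cosets.

Our dimension bounds are not explicit, and we prove no admissibility
result for Cartan decompositions of higher rank.

All locally compact groups and groupoids are Hausdorff and second
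countable, apart from an auxiliary topology in Lemma~\ref{lem-small}.
The letter $G$ denotes a totally disconnected locally compact group,
$K$ a compact open subgroup, and $m$ the left Haar measure with
$m(K)=1$.  We write $\lambda$ for the left regular representation and
$L(G)$ for the von Neumann algebra it generates.  A set is
\emph{pre-compact} if its closure is compact.

Sections \ref{sec-prelim} and \ref{sec-ex} contain definitions and
examples.  The admissibility theorem is proved in
Section~\ref{sec-adm}, and Section~\ref{sec-inj} relates injectivity
to double cosets.  We state the dichotomy in Section~\ref{sec-main}
and prove it in Section~\ref{sec-proof}, except for a Haagerup
inequality which is deferred to Section~\ref{sec-haag}.
Appendix~\ref{app-gromov} collects the facts we need about Gromov
products, and Appendix~\ref{app-fell} returns to Fell bundles over
groupoids.

\section{Preliminaries}
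\label{sec-prelim}

A \emph{length function} on $G$ is a map $g\mapsto|g|\in[0,\infty)$
which is bounded on compact sets and satisfies $|e|=0$,
$|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$.

\begin{definition}
  \label{def-cartan}
  We say that $G$ has a \emph{rank-one Cartan decomposition} if there
  are a compact set $C\subset G$ and an element $b\in G$ such that
  \begin{enumerate}
  \item $G=\bigcup_{n\ge0}Cb^{n}C$, and
  \item for some length function and some $\epsilon>0$, we have
    $|b^{n}|\ge\epsilon n$ for all $n\ge0$.
  \end{enumerate}
\end{definition}

Suppose that $G$ acts by isometries on a geodesic Gromov hyperbolic
space $X$ with base point $o$.  We always assume that
$g\mapsto d_{X}(o,go)$ is bounded on compact sets.  An element $a$ is
\emph{loxodromic} if $d_{X}(o,a^{n}o)$ grows linearly.  The sequences
$a^{n}o$ and $a^{-n}o$ then converge to two distinct points of
$\partial X$, called the \emph{endpoints} of $a$.  Two loxodromic
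elements are \emph{independent} if they have no common endpoint.  The
action is \emph{non-elementary} if there are two independent
loxodromic elements, and in that case there are infinitely many
pairwise independent ones.

The next definition is that of Bestvina and Fujiwara \cite{BF} with
``finite'' replaced by ``pre-compact''.

\begin{definition}
  \label{def-wpd}
  A loxodromic element $a$ is a \emph{WPD element} if for each $r>0$
  the set
  \[
    \set{g\in G: d_{X}(o,go)\le r\text{ and }d_{X}(a^{N}o,ga^{N}o)\le r}
  \]
  is pre-compact for all sufficiently large $N$.  A \emph{WPD action}
  is a non-elementary action with a WPD element.
\end{definition}

A \emph{twist} over $G$ is a locally compact central extension
$\T\to E\to G$.  A \emph{twisted representation} is a strongly
continuous unitary representation $\pi$ of $E$ with $\pi(z)=zI$ for
$z\in\T$.  These correspond to the representations of the
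$C^{*}$-algebra $C^{*}(G;E)$ of the associated Fell line bundle
\cite[\S2]{MW}.  The trivial twist gives $C^{*}(G)$.

We call $G$ \emph{uniformly admissible} if, for each compact open
subgroup $U$, the spaces of $U$-fixed vectors in the irreducible
unitary representations of $G$ have bounded dimension.

\section{Examples}
\label{sec-ex}

\begin{example}[Locally finite graphs]
  \label{ex-graph}
  Let $G$ act on a connected locally finite hyperbolic graph $X$ with
  compact open vertex stabilizers.  Each set
  $\set{g:d_{X}(o,go)\le r}$ is compact, so every non-elementary
  action of this kind is a WPD action.  The \emph{limit set} is the
  compact set of accumulation points of $Go$ in $\partial X$.

  A compactly generated $G$ is \emph{hyperbolic} if its Cayley--Abels
  graph is.  The action on that graph is non-elementary exactly when
  $G$ is not amenable \cite{CCMT}, and the limit set is the whole
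  boundary.
\end{example}

\begin{example}[Trees]
  \label{ex-tree}
  Let $T$ be a locally finite tree and $G$ a closed subgroup of
  $\Aut(T)$.  If the action is elementary, then $G$ is compact, fixes
  an end, or preserves a pair of ends.  In each of these cases $G$ is
  amenable.  Hence the action is non-elementary with limit set
  $\partial T$ in each of the following situations:
  \begin{enumerate}
  \item $T$ has at least three ends, and $G$ is non-compact and
    transitive on $\partial T$;
  \item $G$ is non-amenable and preserves no proper subtree.
  \end{enumerate}
\end{example}

\begin{example}[Splittings over compact open subgroups]
  Let $G$ act non-elementarily on a tree of arbitrary valence with
  compact open edge stabilizers.  Suppose that $a$ is loxodromic and
  $o$ is on its axis.  For large $N$, an element that moves $o$ and
  $a^{N}o$ by at most $r$ carries a middle edge of $[o,a^{N}o]$ to an
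  edge of the same segment.  Such elements fill up at most finitely
  many cosets of an edge stabilizer, so the action is a WPD action.
  This covers the non-degenerate amalgams and HNN extensions over
  compact open subgroups.  The action need not be proper.
\end{example}

\section{The Admissibility Theorem}
\label{sec-adm}

Fix a twist $E$ over $G$.  We call a compact subgroup $V$ of $E$
\emph{small} if it maps isomorphically onto an open subgroup of $G$.
Given a twisted representation $\pi$, we let
$P_{V}=\int_{V}\pi(v)\,dv$ be the projection onto the $V$-fixed
vectors.

\begin{thm}[Admissibility Theorem]
  \label{thm-adm}
  Suppose that $G$ has a rank-one Cartan decomposition and that $E$ is
  a twist over $G$.  Then for each small subgroup $U$, the rank of
  $P_{U}$ is bounded over all irreducible twisted representations.  In
  particular, $C^{*}(G;E)$ is CCR and $G$ is uniformly admissible.
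\end{thm}

The first lemma is only needed to accommodate the twist.

\begin{lemma}
  \label{lem-small}
  Small subgroups exist.  They are compact open subgroups, and form a
  neighborhood basis at the identity, for a finer totally disconnected
  locally compact group topology on $E$.
\end{lemma}
\begin{proof}
  The preimage of $K$ in $E$ is compact, so it has a
  finite-dimensional unitary representation $\rho$ with $\rho(z)=zI$
  for $z\in\T$.  The induced map of the profinite group $K$ into the
  projective unitary group has finite image.  Thus $\rho$ is given by
  a character on the preimage of an open subgroup of $K$.  The kernel
  of this character is small.

  Open subgroups and conjugates of small subgroups are small.  Two
  small subgroups give two splittings of $E$ over the intersection of
  their images.  These differ by a continuous character of a profinite
  group, and such a character has open kernel.  Hence the intersection
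  of two small subgroups is open in both.  The assertion follows.
\end{proof}

Let $C$, $b$ and $|\cdot|$ be as in Definition~\ref{def-cartan}.  We
pull the length function back to $E$, and we also write $b$ for a
fixed lift of $b$.  The next identity is well known in the theory of
tidy subgroups (cf.\ \cite{Mol}).

\begin{lemma}
  \label{lem-markov}
  Every small subgroup contains a small subgroup $V$ such that, in
  every twisted representation,
  \[
    P_{V}\pi(b^{n})P_{V}=\bigl(P_{V}\pi(b)P_{V}\bigr)^{n}
    \quad\text{for all $n\ge1$.}
  \]
\end{lemma}
\begin{proof}
  We apply \cite[Lemma~1]{Wil} in the topology of
  Lemma~\ref{lem-small}.  It says that every compact open subgroup
  contains an open subgroup $V$ such that $V=V_{-}V_{+}$, where
  \[
    V_{-}=\bigcap_{n\ge0}b^{-n}Vb^{n}\quad\text{and}\quad
    V_{+}=\bigcap_{n\ge0}b^{n}Vb^{-n}.
  \]
  For $i,j\ge0$ we get
  \[
    b^{i}Vb^{j}=(b^{i}V_{-}b^{-i})\,b^{i+j}\,(b^{-j}V_{+}b^{j})
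    \subset Vb^{i+j}V.
  \]
  Therefore
  \[
    P_{V}\pi(b^{i})P_{V}\pi(b^{j})P_{V}
    =\int_{V}P_{V}\pi(b^{i}vb^{j})P_{V}\,dv=P_{V}\pi(b^{i+j})P_{V}.
    \qedhere
  \]
\end{proof}

For a twisted representation $\pi$ and a small subgroup $V$, put
\[
  \HH_{V}(R):=\operatorname{span}\set{P_{V}\pi(g)P_{V}:|g|\le R}
  \quad\text{and}\quad \HH_{V}:=\bigcup_{R}\HH_{V}(R).
\]
The product of $P_{V}\pi(g)P_{V}$ and $P_{V}\pi(h)P_{V}$ is a finite
convex combination of the operators $P_{V}\pi(gvh)P_{V}$ with
$v\in V$.  So $\HH_{V}$ is a $*$-algebra with unit $P_{V}$, and
\begin{equation}
  \label{eq-filt}
  \HH_{V}(R)\HH_{V}(R')\subset\HH_{V}(R+R'+r_{V}),
  \quad\text{where $r_{V}=\sup_{v\in V}|v|$.}
\end{equation}

\begin{lemma}
  \label{lem-linear}
  For each small subgroup $V$ there are finite sets $F,F'\subset E$
  such that $\HH_{V}$ is spanned by the operators
  \begin{equation}
    \label{eq-span}
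    P_{V}\pi(fb^{n}f')P_{V}\qquad(f\in F,\ f'\in F',\ n\ge0).
  \end{equation}
  Furthermore, $\dim\HH_{V}(R)=O(R)$ as $R\to\infty$.
\end{lemma}
\begin{proof}
  The subgroup $\T V$ is open in the original topology of $E$, and the
  preimage of $C$ is compact.  So this preimage is contained in both
  $\T VF$ and $F'V\T$ for suitable finite sets $F$ and $F'$.  If the
  image of $g$ lies in $Cb^{n}C$, then $P_{V}\pi(g)P_{V}$ is a scalar
  multiple of an operator \eqref{eq-span} with the same $n$.  In that
  case $\epsilon n\le|b^{n}|\le|g|+2\sup_{C}|\cdot|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-adm}]
  Let $\pi$ be the direct sum of a set of representatives of the
  irreducible twisted representations.  Let $F$ and $F'$ be the sets
  given by Lemma~\ref{lem-linear} for $U$.  Choose a small subgroup
  $V\subset U$ as in Lemma~\ref{lem-markov} such that
  \[
    fVf^{-1}\subset U\quad\text{and}\quad f'^{-1}Vf'\subset U
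    \quad\text{for all $f\in F$ and $f'\in F'$.}
  \]
  Then $P_{U}\pi(f)=P_{U}\pi(f)P_{V}$ and
  $\pi(f')P_{U}=P_{V}\pi(f')P_{U}$.  With $S=P_{V}\pi(b)P_{V}$ and
  $S^{0}=P_{V}$, we have
  \[
    P_{U}\pi(fb^{n}f')P_{U}
    =\bigl(P_{U}\pi(f)P_{V}\bigr)\,S^{n}\,\bigl(P_{V}\pi(f')P_{U}\bigr).
  \]
  Since $P_{U}\in\HH_{V}$, all of the factors on the right belong to
  $\HH_{V}$.  Thus $\HH_{U}$ is contained in the unital subalgebra
  $\A$ of $\HH_{V}$ generated by $S$ and the finitely many operators
  $P_{U}\pi(f)P_{V}$ and $P_{V}\pi(f')P_{U}$.

  By \eqref{eq-filt} and Lemma~\ref{lem-linear} for $V$, the products
  of at most $n$ of these generators span a space of dimension $O(n)$.
  So $\A$ has Gelfand--Kirillov dimension at most one.  The theorem of
  Small, Stafford and Warfield \cite{SSW} states that a finitely
  generated algebra over a field with Gelfand--Kirillov dimension at
  most one satisfies a polynomial identity.  Hence $\HH_{U}$ satisfies
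  a nonzero multilinear identity, say of degree $D$.

  Now restrict to an irreducible summand of $\pi$, acting on a Hilbert
  space $H$.  The image of $\HH_{U}$ is weakly dense in $B(P_{U}H)$.
  A multilinear identity passes to the weak closure one variable at a
  time.  Since $M_{k}(\mathbf{C})$ satisfies no identity of degree
  less than $2k$, we get $\dim P_{U}H\le D/2$.

  Finally, if $\phi\in C_{c}(E)$, then $\pi(\phi)P_{U}\to\pi(\phi)$ in
  norm as $U$ shrinks.  So $C^{*}(G;E)$ acts by compact operators on
  $H$.  For the trivial twist, every compact open subgroup of $G$ is
  small, and we obtain uniform admissibility.
\end{proof}

\begin{remark}
  The same argument applied to the regular representation shows that
  the Hecke algebra of each pair $(G,U)$ satisfies a polynomial
  identity.  These algebras have countable dimension over
  $\mathbf{C}$, so their simple modules are finite-dimensional by
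  Kaplansky's theorem.  Hence every irreducible smooth complex
  representation of $G$, unitary or not, is admissible.
\end{remark}

\section{Injectivity and Double Cosets}
\label{sec-inj}

An injective von Neumann algebra $N\subset B(H)$ is semidiscrete, so
the multiplication map $N\odot N'\to B(H)$ is contractive for the
minimal tensor norm (see \cite[Theorems 3.8.5 and~9.3.3]{BO}).  This
is the only consequence of injectivity that we use.

\begin{lemma}
  \label{lem-count}
  Suppose that $G$ is unimodular and $L(G)$ is injective.  Let $S$ be
  a union of $k$ distinct $K$-double cosets.  Suppose that
  $\|\lambda(\phi)\|\le P\|\phi\|_{2}$ for all $\phi\in L^{2}(G)$
  supported in $S$.  Then $k\le P^{4}$.
\end{lemma}
\begin{proof}
  First let $\Phi\in L^{2}(G\times G)$ be supported in $S\times S$,
  and let $\xi\in L^{2}(G\times G)$.  Put
  $\phi(s)=\|\Phi(s,\cdot)\|_{2}$ and $\eta(s)=\|\xi(s,\cdot)\|_{2}$.
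  The hypothesis in the second variable gives
  $\|(\Phi*\xi)(s,\cdot)\|_{2}\le P\,(\phi*\eta)(s)$.  Using it again
  in the first variable, we get
  \begin{equation}
    \label{eq-prod}
    \|(\lambda\otimes\lambda)(\Phi)\|\le P^{2}\|\Phi\|_{2}.
  \end{equation}

  Now let $\Phi=\sum_{D}m(D)^{-1}\,1_{D}\otimes1_{D}$, where $D$ runs
  over the double cosets in $S$.  Then $\|\Phi\|_{2}=\sqrt k$.  Let
  $\rho$ be the right regular representation.  By unimodularity,
  $\lambda(1_{D})1_{K}=1_{D}=\rho(1_{D})^{*}1_{K}$.  Therefore
  \[
    k=\sum_{D}m(D)^{-1}
    \bigl(\rho(1_{D})\lambda(1_{D})1_{K}\mid1_{K}\bigr)
    \le\|(\lambda\otimes\rho)(\Phi)\|,
  \]
  where the inequality is semidiscreteness.  Since $\rho$ is
  equivalent to $\lambda$, \eqref{eq-prod} gives $k\le P^{2}\sqrt k$.
\end{proof}

We record one consequence that needs no negative curvature.

\begin{cor}
  Suppose that $G$ is unimodular and generated by a compact symmetric
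  set $B=KBK$ containing $K$.  Suppose also that $G$ has rapid decay;
  that is, there is a polynomial $P$ such that
  $\|\lambda(\phi)\|\le P(n)\|\phi\|_{2}$ whenever $\phi$ is supported
  in $B^{n}$.  Then the following are equivalent.
  \begin{enumerate}
  \item $C^{*}(G)$ is nuclear.
  \item $L(G)$ is injective.
  \item The number of $K$-double cosets in $B^{n}$ is polynomially
    bounded.
  \end{enumerate}
\end{cor}
\begin{proof}
  It is standard that (a) implies (b), and (b) implies (c) by
  Lemma~\ref{lem-count}.  The last implication is an instance of a
  result of Kirchberg and Vaillant \cite{KV}.  Let $U\subset K$ be an
  open subgroup, and let $\A_{n}\subset C^{*}(G)$ be the space of
  $U$-biinvariant functions supported in $B^{n}$.  Its dimension is
  polynomially bounded.  If $D$ is a $C^{*}$-algebra and
  $x\in\A_{n}\odot D$, then an Auerbach basis gives
  $\|x\|_{\max}\le(\dim\A_{n})\|x\|_{\min}$.  Applying this to
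  $(x^{*}x)^{j}$ and taking roots shows that the two norms agree.  So
  the closure of $\bigcup_{n}\A_{n}$ is nuclear, and $C^{*}(G)$ is the
  inductive limit of these algebras as $U$ shrinks.
\end{proof}

\section{The Dichotomy}
\label{sec-main}

Here is our main result.

\begin{thm}[The Dichotomy Theorem]
  \label{thm-main}
  Suppose that the totally disconnected locally compact group $G$ has
  a WPD action.  Then the following are equivalent.
  \begin{enumerate}
  \item $G$ is uniformly admissible.
  \item $G$ is type~I.
  \item $C^{*}_{r}(G)$ is nuclear.
  \item $L(G)$ is injective.
  \item $G$ has a rank-one Cartan decomposition.
  \item There are a compact normal subgroup $W$ and a locally finite
    tree $T$ with at least three ends such that $G/W$ is isomorphic to
    a closed non-compact subgroup of $\Aut(T)$ which is transitive on
    $\partial T$.
  \end{enumerate}
  When these conditions hold, $C^{*}(G;E)$ is CCR for every twist $E$.
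\end{thm}

For actions on locally finite graphs, the dividing line can be read
off from the given action.

\begin{thm}
  \label{thm-graph}
  Suppose that $G$ acts non-elementarily on a connected locally finite
  hyperbolic graph with compact open vertex stabilizers.  If $G$ is
  transitive on its limit set, then $G$ has a rank-one Cartan
  decomposition, and so is uniformly admissible and CCR.  Otherwise
  $L(G)$ is not injective.
\end{thm}

In view of Example~\ref{ex-tree}, and since compact groups are
uniformly admissible, this contains Nebbia's conjecture and its
converse.

\begin{cor}
  Let $T$ be a locally finite tree with at least three ends, and let
  $G$ be a closed subgroup of $\Aut(T)$.
  \begin{enumerate}
  \item If $G$ is transitive on $\partial T$, then $G$ is uniformly
    admissible and CCR.
  \item If $G$ is non-amenable, preserves no proper subtree, and is
    not transitive on $\partial T$, then $L(G)$ is not injective.
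  \end{enumerate}
\end{cor}

\begin{remark}
  \label{rem-ccmt}
  Caprace, Cornulier, Monod and Tessera \cite[Theorems D and~8.1]{CCMT}
  proved that a non-amenable hyperbolic locally compact group has a
  cocompact amenable closed subgroup if and only if it is transitive
  on its boundary.  They also proved that a totally disconnected group
  of this kind satisfies condition~(f) of Theorem~\ref{thm-main}.  We
  use the latter fact to obtain (f), and Theorem~\ref{thm-graph} does
  not depend on it.
\end{remark}

Combining Remark~\ref{rem-ccmt} with Example~\ref{ex-graph} and
Theorem~\ref{thm-graph} gives the following.

\begin{cor}
  A non-amenable, totally disconnected, hyperbolic locally compact
  group is CCR if it has a cocompact amenable closed subgroup.
  Otherwise its von Neumann algebra is not injective.
\end{cor}

\section{Proof of the Main Theorem}
\label{sec:placeholder}\label{sec-proof}

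Fix a WPD action of $G$ on $X$.  Put $|g|=0$ for $g\in K$, and
\[
  |g|=\Bigl\lceil\sup_{k,k'\in K}d_{X}(ko,gk'o)\Bigr\rceil
  \quad\text{for $g\notin K$.}
\]
This is an integer-valued $K$-biinvariant length function, and it
differs from $d_{X}(o,go)$ by a bounded amount.  Hence the
left-invariant pseudo-metric $d(g,h)=|g^{-1}h|$ on $G$ satisfies the
four-point inequality \eqref{eq-four} for some $\delta\ge0$.

\begin{conventions}
  Gromov products $(p\mid q)_{z}$ are taken with respect to $d$.  We
  say that $z$ is \emph{$t$-between} $p$ and $q$ if
  $(p\mid q)_{z}\le t$; that is, if $d(p,z)+d(z,q)\le d(p,q)+2t$.
\end{conventions}

Choose pairwise independent loxodromic elements $a_{0},\dots,a_{4}$
such that $a_{0}$ is a WPD element.  Their ten endpoints are distinct.
So there is a $c_{0}\ge0$ such that, for every $N\ge1$, the Gromov
product at $e$ of any two of the ten elements $a_{i}^{\pm N}$ is at
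most $c_{0}$.  Put
\[
  c=c_{0}+\delta,\qquad c_{1}=c+2\delta\quad\text{and}\quad
  \theta=2c_{1}+2\delta.
\]
Now take $N$ so large that the elements $a:=a_{0}^{N}$ and
$f_{i}:=a_{i+1}^{N}$, for $0\le i\le3$, all have length greater than
$4c_{1}$, and so that
\[
  Q:=\set{\gamma\in G:|\gamma|\le7\theta\text{ and }
    |a^{-1}\gamma a|\le7\theta}
\]
is compact.  We refer to $a^{\pm1}$ and the $f_{i}^{\pm1}$ as the
\emph{basic letters}.  By \eqref{eq-four}, for each $g\in G$,
\begin{equation}
  \label{eq-one}
  \text{at most one basic letter $s$ satisfies $(g\mid s)_{e}>c$.}
\end{equation}

A word $s_{1}\cdots s_{n}$ in elements of $G$ is \emph{straight} if
$|s_{i}|>2c_{1}$ and $(s_{i}^{-1}\mid s_{i+1})_{e}\le c$ for all $i$.
Reduced words in the basic letters are straight, and so are the
inverses of straight words.  The \emph{vertices} of the word are the
elements $z_{i}=s_{1}\cdots s_{i}$ for $0\le i\le n$.  For a straight
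word, Lemma~\ref{lem-chain} shows that
\begin{equation}
  \label{eq-straight}
  \text{$z_{j}$ is $c_{1}$-between $z_{i}$ and $z_{l}$ whenever
    $i\le j\le l$.}
\end{equation}
In particular, since lengths are integers,
\begin{equation}
  \label{eq-increase}
  |z_{i+1}|\ge|z_{i}|+|s_{i+1}|-2c_{1}\quad\text{and}\quad
  |z_{i+1}|\ge|z_{i}|+1.
\end{equation}

Bounded sets in $G$ need not be pre-compact.  We recover compactness
by looking at the places where a copy of the letter $a$ lies between
two points.  For $p,q\in G$, let
\[
  M(p,q):=\set{u\in G:d(p,u)+|a|+d(ua,q)\le d(p,q)+3\theta}.
\]
Note that $gM(p,q)=M(gp,gq)$, and that $M(p,q)$ depends only on the
cosets $pK$ and $qK$.

\begin{lemma}
  \label{lem-marker}
  Let $p,q\in G$.
  \begin{enumerate}
  \item If $u,u'\in M(p,q)$ and $d(p,u)=d(p,u')$, then $u'\in uQ$.
  \item The set $M(p,q)$ is pre-compact.
  \item If $u$ is a vertex of a straight word $w$ and is followed by
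    the letter $a$, then $u\in M(e,w)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  If $u\in M(p,q)$, then $u$ and $ua$ are both $\frac32\theta$-between
  $p$ and $q$, and
  \[
    d(p,u)+|a|-3\theta\le d(p,ua)\le d(p,u)+|a|.
  \]
  In the situation of (a), Lemma~\ref{lem-line} therefore gives
  $d(u,u')\le3\theta+2\delta$ and $d(ua,u'a)\le6\theta+2\delta$.  So
  $u^{-1}u'\in Q$.  Part~(b) follows because $d(p,u)$ takes only
  finitely many values on $M(p,q)$.  For (c), two applications of
  \eqref{eq-straight} give $|u|+|a|+d(ua,w)\le|w|+4c_{1}$.
\end{proof}

Let $G_{0}$ be the kernel of the modular function.  It is an open,
normal, unimodular subgroup which contains $K$ and all commutators.
Our Cartan element will be
\[
  b:=af_{0}a^{-1}f_{0}^{-1}\in G_{0}.
\]
By \eqref{eq-increase} we have $|b^{n}|\ge4n$, so $b$ is loxodromic.
Put $J=|a|+1$.

Suppose that $g\in G$ and $|g|>2c_{1}$.  By \eqref{eq-one} there is an
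$f\in\{f_{1},f_{2},f_{3}\}$ such that
$(g^{\pm1}\mid f^{\pm1})_{e}\le c$ for all choices of signs.  Let
$\hat g=fgf$, and define two \emph{blocks}
\[
  \bx:=b\,\hat g\,b\,\hat g^{-1}\quad\text{and}\quad
  \by:=b^{\,|b\hat g|+J}.
\]
We regard them as words in $g^{\pm1}$ and the basic letters.  Both
represent elements of $G_{0}$, and both begin with the letter $a$.
Let $W_{n}$ be the set of the $2^{n}$ formal products of $n$ blocks.
In such a product, $g^{\pm1}$ is adjacent only to $f^{\pm1}$, and no
basic letter is adjacent to its inverse.  So every word in $W_{n}$ is
straight.  Let $S_{n}:=KW_{n}K\subset G_{0}$.

The estimate we need is the following.  We defer its proof to
Section~\ref{sec-haag}.

\begin{prop}
  \label{prop-haag}
  There is a constant $\kappa$, depending on $g$ but not on $n\ge1$,
  such that
  \[
    \|\phi*\xi\|_{2}\le(\kappa n)^{3/2}\|\phi\|_{2}\|\xi\|_{2}
  \]
  for all $\phi,\xi\in L^{2}(G_{0})$ with $\phi$ supported in $S_{n}$.
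\end{prop}

\begin{prop}
  \label{prop-cartan}
  If $L(G)$ is injective, then $G=\bigcup_{n\ge0}Cb^{n}C$ for some
  compact set $C$.
\end{prop}
\begin{proof}
  For any $g\in G$, there is a basic letter $s$ with
  $(g^{-1}\mid s)_{e}\le c$, and then $|gs|\ge|s|-2c>2c_{1}$.  So it
  suffices to treat the elements $g$ with $|g|>2c_{1}$, provided the
  compact set we find does not depend on $g$.  Fix such a $g$, and
  form $\bx$ and $\by$ as above.

  Since $G_{0}$ is open, $L(G_{0})$ is the range of a conditional
  expectation on $L(G)$, and so is injective.  By
  Lemma~\ref{lem-count} and Proposition~\ref{prop-haag}, $S_{n}$
  contains at most $(\kappa n)^{6}$ double cosets.  For large $n$ this
  is less than $2^{n}$.  Hence two distinct words in $W_{n}$ lie in
  the same double coset.  Looking at the first block in which they
  differ, we can write them as
  \[
    w=u\,\bx\cdots\quad\text{and}\quad w'=u\,\by\cdots,
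    \qquad\text{with $kw\in w'K$ for some $k\in K$.}
  \]
  By \eqref{eq-straight}, the vertices of $w'$ and the $k$-translates
  of the vertices of $w$ are all $c_{1}$-between $e$ and $w'$.

  Both blocks begin with $a$.  So Lemma~\ref{lem-marker}(c) shows that
  $u$ and $ku$ belong to $M(e,w')$.  As $|ku|=|u|$,
  Lemma~\ref{lem-marker}(a) gives
  \[
    \gamma:=u^{-1}ku\in Q.
  \]

  Next let $z=kub\hat g$.  Both $z$ and $za$ are $k$-translates of
  vertices of $w$, and
  \[
    |u|\le|z|\le|u|+|b\hat g|\quad\text{and}\quad |z|<|za|\le|z|+|a|.
  \]
  The elements $ub^{j}$ with $0\le j\le|b\hat g|+J$ are vertices of
  $w'$, and their lengths increase by at least one at each step.  Let
  $j$ be the largest of these indices with $|ub^{j}|\le|z|$.  Then
  $j\le|b\hat g|$, and
  \[
    |ub^{j+J}|\ge|ub^{j+1}|+|a|>|z|+|a|\ge|za|.
  \]
  Thus $ub^{j}$, $z$, $za$ and $ub^{j+J}$ are listed in order of
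  length, and each is $c_{1}$-between $e$ and $w'$.  Applying
  Lemma~\ref{lem-line} three times gives
  \begin{align*}
    d(ub^{j},z)+|a|+d(za,ub^{j+J})&\le|ub^{j+J}|-|ub^{j}|+3\theta\\
    &\le d(ub^{j},ub^{j+J})+3\theta.
  \end{align*}
  In other words, $z\in ub^{j}M(e,b^{J})$.  Since $z=u\gamma bfgf$, we
  conclude that
  \[
    g\in f^{-1}b^{-1}Q^{-1}\;b^{j}\;M(e,b^{J})f^{-1}.
  \]
  There are only three possibilities for $f$.  The sets $Q$ and
  $M(e,b^{J})$ are pre-compact and do not depend on $g$.  This proves
  the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graph}]
  By Example~\ref{ex-graph} the action is a WPD action, so the
  notation above applies.  Here the balls for $|\cdot|$ are compact.
  Let $\Lambda$ be the limit set.

  Suppose that $L(G)$ is injective.  Then $G=\bigcup_{n}Cb^{n}C$ by
  Proposition~\ref{prop-cartan}.  Each point of $\Lambda$ is the limit
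  of a sequence $\gamma_{i}b^{n_{i}}\gamma_{i}'o$ with
  $\gamma_{i},\gamma_{i}'\in C$ and $n_{i}\to\infty$.  We may assume
  that $\gamma_{i}\to\gamma$, and then the point is
  $\gamma\cdot\lim_{n}b^{n}o$.  Hence $G$ is transitive on $\Lambda$.

  Conversely, suppose that $G$ is transitive on $\Lambda$, and let
  $\omega=\lim_{n}a^{n}o$.  Countably many translates of the compact
  set $K\omega$ cover $\Lambda$.  By Baire's theorem, the orbit
  $K\omega$ is open in $\Lambda$.  So $\Lambda=C\omega$ for some
  compact set $C$.  Put $t=c_{1}+\delta+\sup_{C}|\cdot|$.

  Given $g\in G$, use \eqref{eq-one} to choose $f\in\{f_{0},f_{1}\}$
  with $(g^{-1}\mid f)_{e}\le c$.  Lemma~\ref{lem-chain} applies to
  the sequence $e,g,gf,gfa,\dots,gfa^{n}$, so
  $(e\mid gfa^{n})_{g}\le c_{1}$ for all $n$.  Choose $\gamma\in C$
  with $gf\omega=\gamma\omega$.  Then
  $(gfa^{n}\mid\gamma a^{n})_{g}\to\infty$, and \eqref{eq-four} gives
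  $(e\mid\gamma a^{n})_{g}\le c_{1}+\delta$ for large $n$.  Therefore
  $\gamma^{-1}g$ is $t$-between $e$ and $a^{n}$ for large $n$.  So is
  each $a^{j}$ with $0\le j\le n$.  If $n$ is large, then one of these
  has length within $|a|$ of $|\gamma^{-1}g|$, and
  Lemma~\ref{lem-line} gives
  \[
    d(a^{j},\gamma^{-1}g)\le|a|+2t+2\delta.
  \]
  Thus $g\in Ca^{j}C'$, where $C'$ is the ball of radius
  $|a|+2t+2\delta$.  This is a rank-one Cartan decomposition, and
  Theorem~\ref{thm-adm} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
  If (f) holds, then $G$ acts on $T$ with compact open stabilizers.
  So (e) follows from Example~\ref{ex-tree} and
  Theorem~\ref{thm-graph}.  Theorem~\ref{thm-adm} shows that (e)
  implies (a) and the final assertion.  A uniformly admissible group
  is CCR, and the implications from (b) to (c) and from (c) to (d) are
  standard.

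  Suppose that (d) holds.  By Proposition~\ref{prop-cartan}, $G$ is
  generated by the compact set $C\cup\{b\}$.  If $g\in Cb^{n}C$, then
  $g$ has word length at most $n+2$, while
  $4n\le|g|+2\sup_{C}|\cdot|$.  Hence the orbit map is a
  quasi-isometric embedding of the Cayley--Abels graph of $G$ into
  $X$.  It follows that this graph is hyperbolic and that the action
  on it is non-elementary.  By Theorem~\ref{thm-graph}, $G$ is
  transitive on its boundary.  Now (f) follows from
  Remark~\ref{rem-ccmt}.
\end{proof}

\section{Proof of Proposition~\ref{prop-haag}}
\label{sec-haag}

We follow the centroid argument for rapid decay (see \cite{CR}).  The
inequality need not hold for functions with arbitrary support, since
bounded sets may have infinite measure.  It holds on $S_{n}$ because
the letter $a$ occurs at bounded intervals along our words.

Let $L$ be an integer which bounds the sum of the lengths of the
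letters in each of $\bx$ and $\by$.  Put
\[
  t=2c_{1}+L+\delta\quad\text{and}\quad
  \Sigma_{n}=\bigcup_{i=0}^{n}K(W_{i}\cup W_{i}^{-1})K,
\]
where $W_{0}$ consists of the empty word.

\begin{lemma}
  \label{lem-thin}
  There is a constant $\kappa$ such that, for all $z\in G$ and
  $n\ge1$,
  \[
    m\bigl(\set{u\in\Sigma_{n}:(e\mid z)_{u}\le t}\bigr)\le\kappa n.
  \]
\end{lemma}
\begin{proof}
  Fix an integer $I\ge t$.  Let $Z$ be the finite set of elements
  represented by subwords of words in $W_{I+1}\cup W_{I+1}^{-1}$, and
  let $Q_{1}=KZK$.  Suppose that $(e\mid z)_{u}\le t$ and that
  $u=kwk'$, where $k,k'\in K$ and $w\in W_{i}\cup W_{i}^{-1}$ with
  $i\le n$.  If $i\le I$, then $u\in Q_{1}$.

  Suppose that $i>I$.  Each of $\bx^{\pm1}$ and $\by^{\pm1}$ contains
  the letter $a$.  Let $v$ be a vertex of $w$ at which a letter $a$ of
  the $(i-I)$th block begins, and put $p=kv$.  Then $u\in pQ_{1}$ and
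  $|p|\le nL$.  At least $I$ further letters follow, so
  $|u|\ge|pa|+I$ by \eqref{eq-increase}.  Using \eqref{eq-sum} and
  \eqref{eq-straight}, we get
  \[
    (pa\mid u)_{e}\ge|pa|-c_{1}\quad\text{and}\quad
    (u\mid z)_{e}\ge|u|-t\ge|pa|.
  \]
  By \eqref{eq-four}, $(pa\mid z)_{e}\ge|pa|-c_{1}-\delta$.  This says
  that $|pa|+d(pa,z)\le|z|+\theta$.  We also have
  $|p|+|a|\le|pa|+2c_{1}$.  Therefore $p\in M(e,z)$.

  By Lemma~\ref{lem-marker}(a), the elements of $M(e,z)$ of length at
  most $nL$ are covered by $nL+1$ left translates of $Q$.  So the
  measure in question is at most $m(Q_{1})+(nL+1)\,m(QQ_{1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-haag}]
  All integrals below are over $G_{0}$.  Let
  \[
    \Omega=\set{(u,v)\in G_{0}\times G_{0}:u\in\Sigma_{n}\text{ and }
      (u^{-1}\mid v)_{e}\le t},
  \]
  and for $\psi\in L^{2}(G_{0})$ put
  $\tilde\psi(u,v)=1_{\Omega}(u,v)\psi(uv)$.  We have
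  $(u^{-1}\mid v)_{e}=(e\mid uv)_{u}$.  So the substitution $z=uv$ and
  Lemma~\ref{lem-thin} give
  \begin{equation}
    \label{eq-tilde}
    \|\tilde\psi\|_{2}^{2}\le\kappa n\,\|\psi\|_{2}^{2}.
  \end{equation}

  Suppose that $s\in S_{n}$ and $s'\in G_{0}$.  Write
  $s=k\beta_{1}\cdots\beta_{n}k'$, where $k,k'\in K$ and each
  $\beta_{i}$ is a block.  The points
  $z_{i}=k\beta_{1}\cdots\beta_{i}$ are $c_{1}$-between $e$ and $s$.
  Their lengths run from $0$ to $|s|$ in steps of at most $L$.  Hence
  some $|z_{i}|$ is within $L$ of $(s\mid ss')_{e}$.  By
  Lemma~\ref{lem-centroid}, every $u\in z_{i}K$ is $t$-between each
  pair of the points $e$, $s$ and $ss'$.  For such a $u$, put
  $v=u^{-1}s$ and $w=u^{-1}ss'$.  Then $u$ and $v^{-1}$ belong to
  $\Sigma_{n}$, and the three betweenness relations say that
  \begin{equation}
    \label{eq-three}
    (u,v)\in\Omega,\qquad(u,w)\in\Omega\quad\text{and}\quad
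    (v^{-1},w)\in\Omega.
  \end{equation}
  Thus, for each such pair $(s,s')$, the set of $u\in G_{0}$ for which
  \eqref{eq-three} holds has measure at least $m(K)=1$.

  We may assume that $\phi$ and $\xi$ are nonnegative.  Let
  $\eta\in L^{2}(G_{0})$ be nonnegative as well.  The change of
  variables from $(u,s,s')$ to $(u,v,w)$ preserves Haar measure, and
  $s=uv$, $s'=v^{-1}w$ and $ss'=uw$.  Therefore
  \begin{align*}
    (\phi*\xi\mid\eta)&=\iint\phi(s)\xi(s')\eta(ss')\,ds'\,ds\\
    &\le\iiint\tilde\phi(u,v)\,\tilde\xi(v^{-1},w)\,\tilde\eta(u,w)
      \,du\,dv\,dw\\
    \intertext{which, by the Cauchy--Schwarz inequality and the
    unimodularity of $G_{0}$, is}
    &\le\|\tilde\phi\|_{2}\|\tilde\xi\|_{2}\|\tilde\eta\|_{2}.
  \end{align*}
  The proposition now follows from \eqref{eq-tilde}.
\end{proof}

\appendix

\section{Gromov Products}
\label{app-gromov}

The facts in this appendix are standard.  We include proofs because we
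use them for a pseudo-metric that need not be geodesic.  Recall that
\[
  (p\mid q)_{z}=\tfrac12\bigl(d(z,p)+d(z,q)-d(p,q)\bigr),
\]
so that
\begin{equation}
  \label{eq-sum}
  (p\mid q)_{z}+(z\mid q)_{p}=d(p,z).
\end{equation}
We assume that, for all points,
\begin{equation}
  \label{eq-four}
  (p\mid q)_{z}\ge\min\{(p\mid y)_{z},(y\mid q)_{z}\}-\delta.
\end{equation}

\begin{lemma}
  \label{lem-line}
  If $z$ and $z'$ are $t$-between $p$ and $q$, then
  \[
    d(z,z')\le|d(p,z)-d(p,z')|+2t+2\delta.
  \]
\end{lemma}
\begin{proof}
  By \eqref{eq-sum} we have $(z\mid q)_{p}\ge d(p,z)-t$, and similarly
  for $z'$.  So
  $(z\mid z')_{p}\ge\min\{d(p,z),d(p,z')\}-t-\delta$, which is the
  assertion.
\end{proof}

\begin{lemma}
  \label{lem-chain}
  Let $z_{0},\dots,z_{n}$ be points such that
  $(z_{j-1}\mid z_{j+1})_{z_{j}}\le c$ for $0<j<n$, and
  $d(z_{j},z_{j+1})>2c+3\delta$ for $0<j<n-1$.  Then
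  $(z_{i}\mid z_{l})_{z_{j}}\le c+2\delta$ whenever $i\le j\le l$.
\end{lemma}
\begin{proof}
  We claim that $(z_{i}\mid z_{j+1})_{z_{j}}\le c+\delta$ for $i<j<n$.
  This holds when $j=i+1$.  If $j>i+1$ and it holds for $j-1$, then
  \eqref{eq-sum} gives $(z_{i}\mid z_{j-1})_{z_{j}}>c+2\delta$.  Since
  $(z_{j-1}\mid z_{j+1})_{z_{j}}\le c$, the claim for $j$ follows from
  \eqref{eq-four}.

  It remains to treat $i<j<l-1$.  The claim for the reversed sequence
  gives $(z_{j}\mid z_{l})_{z_{j+1}}\le c+\delta$.  Hence
  $(z_{j+1}\mid z_{l})_{z_{j}}>c+2\delta$.  Since
  $(z_{i}\mid z_{j+1})_{z_{j}}\le c+\delta$, one more use of
  \eqref{eq-four} gives the result.
\end{proof}

\begin{lemma}
  \label{lem-centroid}
  Suppose that $z$ is $c$-between $p$ and $q$, and that
  $|d(p,z)-(q\mid y)_{p}|\le L$.  Then $z$ is $(2c+L+\delta)$-between
  each pair of the points $p$, $q$ and $y$.
\end{lemma}
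\begin{proof}
  We have $(z\mid q)_{p}\ge d(p,z)-c$ and
  $(q\mid y)_{p}\ge d(p,z)-L$.  So \eqref{eq-four} and \eqref{eq-sum}
  give $(p\mid y)_{z}\le c+L+\delta$.  Similarly,
  $(z\mid p)_{q}\ge d(q,z)-c$ and
  \[
    (p\mid y)_{q}=d(p,q)-(q\mid y)_{p}\ge d(q,z)-2c-L.
  \]
  Hence $(q\mid y)_{z}\le2c+L+\delta$.
\end{proof}

\section{An Application: Fell Line Bundles over Groupoids}
\label{app-fell}

The equivalence theorem carries the dichotomy over to groupoids.

\begin{thm}
  Let $\GG$ be a locally compact groupoid with a Haar system and a
  $T_{0}$ orbit space.  Suppose that each isotropy group is either
  compact, or is totally disconnected and has a WPD action.  Then the
  following are equivalent.
  \begin{enumerate}
  \item $C^{*}(\GG)$ is nuclear.
  \item Each non-compact isotropy group satisfies the conditions of
    Theorem~\ref{thm-main}.
  \item $C^{*}(\GG,\B)$ is type~I for the Fell line bundle $\B$ of
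    every twist over $\GG$.
  \end{enumerate}
\end{thm}
\begin{proof}
  By Ramsay's theorem \cite[Theorem~2.1]{Ram}, the orbits are locally
  closed and the orbit space is almost Hausdorff.  By
  \cite[Theorem~3.7]{IW}, an open invariant set of units gives an
  ideal of $C^{*}(\GG,\B)$, and the quotient is the algebra of the
  reduction to the complement.  So the algebra $A_{u}$ of the
  reduction to the orbit of a unit $u$ is a subquotient of
  $C^{*}(\GG,\B)$.  Moreover, $C^{*}(\GG,\B)$ has a composition series
  whose factors are $C_{0}(Y)$-algebras, for locally closed Hausdorff
  subsets $Y$ of the orbit space, with the $A_{u}$ as fibres.  Hence
  $C^{*}(\GG,\B)$ is type~I if each $A_{u}$ is.

  The space $\GG_{u}$ is an equivalence between the reduction to the
  orbit of $u$ and the isotropy group $\GG_{u}^{u}$
  \cite[Example~2.2]{MRW}.  The restriction of $\B$ to $\GG_{u}$, with
  the inner products $xy^{*}$ and $x^{*}y$, is an equivalence between
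  the restricted Fell bundles.  By \cite[Theorem~6.4]{MW}, $A_{u}$ is
  Morita equivalent to the twisted group algebra of $\GG_{u}^{u}$.

  If (a) holds, then each $C^{*}(\GG_{u}^{u})$ is therefore nuclear,
  and (b) follows from Theorem~\ref{thm-main}.  If (b) holds, then
  each of the twisted group algebras is CCR, either by
  Theorem~\ref{thm-main} or by compactness.  This gives (c).  The
  trivial twist shows that (c) implies (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ama} O.~Amann, \emph{Groups of tree-automorphisms and their
    unitary representations}, Ph.D. thesis, ETH Z\"urich, 2003.

\bibitem{Ber} I.~N. Bernstein, \emph{All reductive $p$-adic groups are
    tame}, Funct. Anal. Appl. \textbf{8} (1974), 91--93.

\bibitem{BF} M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of
    subgroups of mapping class groups}, Geom. Topol. \textbf{6}
  (2002), 69--89.

\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$C^{*}$-algebras and
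    finite-dimensional approximations}, Graduate Studies in
  Mathematics, vol.~88, Amer. Math. Soc., 2008.

\bibitem{CCMT} P.-E. Caprace, Y.~Cornulier, N.~Monod, and R.~Tessera,
  \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17}
  (2015), 2903--2947.

\bibitem{CKM} P.-E. Caprace, M.~Kalantar, and N.~Monod, \emph{A type~I
    conjecture and boundary representations of hyperbolic groups},
  Proc. Lond. Math. Soc. \textbf{127} (2023), 447--486.

\bibitem{CR} I.~Chatterji and K.~Ruane, \emph{Some geometric groups
    with rapid decay}, Geom. Funct. Anal. \textbf{15} (2005),
  311--339.

\bibitem{Cio} C.~Ciobotaru, \emph{A note on type~I groups acting on
    $d$-regular trees}, preprint, 2015.

\bibitem{Cla} L.~O. Clark, \emph{CCR and GCR groupoid
    $C^{*}$-algebras}, Indiana Univ. Math. J. \textbf{56} (2007),
  2087--2110.

\bibitem{Haa} U.~Haagerup, \emph{An example of a non nuclear
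    $C^{*}$-algebra, which has the metric approximation property},
  Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{HR} C.~Houdayer and S.~Raum, \emph{Locally compact groups
    acting on trees, the type~I conjecture and non-amenable von
    Neumann algebras}, Comment. Math. Helv. \textbf{94} (2019),
  185--219.

\bibitem{IW} M.~Ionescu and D.~P. Williams, \emph{Remarks on the ideal
    structure of Fell bundle $C^{*}$-algebras}, Houston J. Math.
  \textbf{38} (2012), 1241--1260.

\bibitem{Jol} P.~Jolissaint, \emph{Rapidly decreasing functions in
    reduced $C^{*}$-algebras of groups}, Trans. Amer. Math. Soc.
  \textbf{317} (1990), 167--196.

\bibitem{KV} E.~Kirchberg and G.~Vaillant, \emph{On $C^{*}$-algebras
    having linear, polynomial and subexponential growth}, Invent.
  Math. \textbf{108} (1992), 635--652.

\bibitem{Mol} R.~G. M\"oller, \emph{Structure theory of totally
    disconnected locally compact groups via graphs and permutations},
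  Canad. J. Math. \textbf{54} (2002), 795--827.

\bibitem{MRW} P.~S. Muhly, J.~N. Renault, and D.~P. Williams,
  \emph{Equivalence and isomorphism for groupoid $C^{*}$-algebras},
  J. Operator Theory \textbf{17} (1987), 3--22.

\bibitem{MW} P.~S. Muhly and D.~P. Williams, \emph{Equivalence and
    disintegration theorems for Fell bundles and their
    $C^{*}$-algebras}, Dissertationes Math. \textbf{456} (2008),
  1--57.

\bibitem{Neb} C.~Nebbia, \emph{Groups of isometries of a tree and the
    CCR property}, Rocky Mountain J. Math. \textbf{29} (1999),
  311--316.

\bibitem{Ols} G.~I. Ol'shanskii, \emph{Classification of irreducible
    representations of groups of automorphisms of Bruhat--Tits trees},
  Funct. Anal. Appl. \textbf{11} (1977), 26--34.

\bibitem{Ram} A.~Ramsay, \emph{The Mackey--Glimm dichotomy for
    foliations and other Polish groupoids}, J. Funct. Anal.
  \textbf{94} (1990), 358--374.

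\bibitem{Sem} L.~Semal, \emph{Radu groups acting on trees are CCR},
  J. Aust. Math. Soc. (2024).

\bibitem{SSW} L.~W. Small, J.~T. Stafford, and R.~B. Warfield, Jr.,
  \emph{Affine algebras of Gelfand--Kirillov dimension one are PI},  Math. Proc. Cambridge Philos. Soc. \textbf{97} (1985), 407--414.

\bibitem{Tho} E.~Thoma, \emph{Eine Charakterisierung diskreter Gruppen
    vom Typ~I}, Invent. Math. \textbf{6} (1968), 190--196.

\bibitem{vW} D.~W. van Wyk, \emph{The orbit spaces of groupoids whose
    $C^{*}$-algebras are GCR}, J. Operator Theory \textbf{80} (2018),
  167--185.

\bibitem{Wil} G.~Willis, \emph{The structure of totally disconnected,
    locally compact groups}, Math. Ann. \textbf{300} (1994), 341--363.

\end{thebibliography}

\end{document}
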